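\documentclass[reqno,11pt]{amsart}
\usepackage{enumerate,amssymb,amsmath,amsthm,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{que}[thm]{Question}

\newcommand{\M}{\mathcal M}
\newcommand{\PM}{\mathcal{PM}}
\newcommand{\T}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Com}{\operatorname{Comm}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\SL}{\operatorname{SL}}

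\begin{document}

\title[The moduli space of plane quartics has rigid fundamental group]{The fundamental group of the moduli space of smooth plane quartics is rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Baldi, Farb, Javanpeykar and Stover recently asked for the outer automorphism group and the abstract commensurator of the fundamental group of the moduli space of smooth cubic surfaces. They named the moduli space of smooth plane quartics as a further space whose symmetries should be understood. We settle both questions for plane quartics. Every injective homomorphism from a finite index subgroup of the orbifold fundamental group $\Pi$ of this moduli space to $\Pi$ is induced by an inner automorphism, possibly composed with complex conjugation. Hence $\Out(\Pi)\cong\Z_2$, the abstract commensurator of $\Pi$ is $\Pi\rtimes\Z_2$, and all finite index subgroups of $\Pi$ are co-Hopfian. We also show that the fundamental group of the complement of the discriminant of plane quartics has outer automorphism group $\Z_6$, and that $\Pi$ is not commensurable with the mapping class group of any closed or punctured orientable surface.
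\end{abstract}

\maketitle

\section{Introduction}
The fundamental groups of spaces of smooth projective hypersurfaces are higher-dimensional relatives of the braid groups. Their study goes back to Dolgachev and Libgober~\cite{DL}. They have explicit finite presentations~\cite{Lon,Loo}, and their monodromy representations usually have large kernels~\cite{CT}, but little is known about their structure. For points on a line and for plane cubics one gets familiar groups. The first new case among plane curves is that of quartics. Let $\cU\subset\mathbb P^{14}$ be the space of smooth complex plane quartics, and let
\[
\Pi=\pi_1^{\mathrm{orb}}\bigl(\cU/\PGL_3(\C)\bigr)
\]
be the orbifold fundamental group of their moduli space. Complex conjugation acts on $\Pi$, and we write $\Pi^*=\Pi\rtimes\Z_2$.

For moduli spaces of curves, a theorem of Ivanov~\cite{Iv2}, completed by Korkmaz~\cite{Kor} and Luo~\cite{Luo}, says that outside a few small cases the abstract commensurator of the fundamental group is its extension by complex conjugation, that is, the extended mapping class group. The stronger statement about injections of finite index subgroups was obtained in a series of papers including~\cite{Ir,BeM,BM}. Baldi, Farb, Javanpeykar and Stover~\cite{BFJS} began the corresponding study for hypersurfaces. For the moduli space of smooth cubic surfaces they proved that the kernel of the monodromy into $\operatorname{PU}(4,1)$ is a characteristic subgroup. They asked whether the outer automorphism group is generated by complex conjugation, and whether the abstract commensurator is the resulting extension of degree two~\cite[Questions 1.5]{BFJS}. They also proposed to study automorphisms of other divisor complements in locally symmetric varieties, giving the moduli space of smooth quartic curves as an example. We answer both questions for quartics, in the stronger form concerning injections.

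\begin{thm}\label{thm:main}
Let $\Gamma$ be a finite index subgroup of\/ $\Pi^*$ and let $f\colon\Gamma\to\Pi^*$ be an injective homomorphism. Then there is a unique $g\in\Pi^*$ such that $f(x)=gxg^{-1}$ for all $x\in\Gamma$.
\end{thm}

The proof is completed in Section~\ref{sec:6}. It is specific to quartics, and we make no claim about cubic surfaces.

Smooth plane quartics are the non-hyperelliptic curves of genus three. So $\Pi$ maps onto the mapping class group of genus three. Kuno~\cite{Ku} showed that the kernel $K$ is infinite, and Harris~\cite{Ha} showed that it is free of infinite rank, generated by meridians around the hyperelliptic locus in Teichm\"uller space. This does not reduce Theorem~\ref{thm:main} to Ivanov's theorem. There is no evident reason for $f$ to respect $K$, nor for $f$ to be determined by its effect modulo $K$.

The argument for cubic surfaces in~\cite{BFJS} starts from a computer classification of the epimorphisms onto the Weyl group of type $E_6$, and so needs the whole group. We follow instead Ivanov's general plan of recognizing distinguished elements algebraically and then propagating rigidity along a connected graph. The group $\Pi$ contains a product of a non-abelian free group with two copies of the pure mapping class group of the five-punctured sphere. No such product fits in genus three, and this forces $f$ to send powers of meridians to powers of meridians. Next, $\Pi$ has two families of subgroups which map onto mapping class groups of spheres with eight and with seven punctures. On these quotients $f$ is a conjugation, by a theorem of Bell and Margalit~\cite{BeM}. The conjugating elements are matched along a graph whose connectivity comes from a Lefschetz theorem.

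Section~\ref{sec:2} fixes notation and collects the results that we quote. Section~\ref{sec:3} describes the subgroups attached to separating curves, and Section~\ref{sec:4} proves the connectivity statement. Meridians are recognized in Section~\ref{sec:5}. In Section~\ref{sec:6} we prove Theorem~\ref{thm:main} and deduce (Corollaries~\ref{cor:aut} and~\ref{cor:disc}) that
\[
\Com(\Pi)\cong\Aut(\Pi)\cong\Pi\rtimes\Z_2,\qquad \Out(\Pi)\cong\Z_2,\qquad \Out(\pi_1(\cU))\cong\Z_6.
\]
There we also compare $\Pi$ with mapping class groups (Corollary~\ref{cor:mcg}).

\section{Preliminaries}\label{sec:2}
The \emph{abstract commensurator} $\Com(G)$ of a group $G$ consists of the isomorphisms between finite index subgroups of $G$, two being identified if they agree on a subgroup of finite index. Commensurable groups have isomorphic commensurators.

Let $\Sigma_{g,n}$ be the orientable surface of genus $g$ with $n$ punctures. We write $\M$, $\M^*$ and $\PM$ for the ordinary, extended and pure mapping class groups. Curves are essential simple closed curves up to isotopy, and $t_c$ is the Dehn twist about $c$. A \emph{multitwist} is a product of powers of twists about disjoint curves. Throughout, $S$ is the closed surface of genus three, and $\M[3]\le\M(S)$ is the kernel of the action on $H_1(S;\Z_3)$. A \emph{bounding pair} in $S$ consists of two disjoint homologous nonseparating curves. It cuts $S$ into two two-holed tori. Our general reference is~\cite{FM}.

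\begin{prop}[\cite{Iv1,BLM}]\label{prop:NT}\
\begin{enumerate}
\item The group $\M[3]$ is torsion free. If a subgroup $H\le\M[3]$ preserves a multicurve $\sigma$, then it preserves each curve of $\sigma$ and each component $S_j$ of $S\setminus\sigma$. Its images $H_j\le\PM(S_j)$ are torsion free, and the kernel of $H\to\prod H_j$ is central and consists of multitwists about $\sigma$.
\item Every $H\le\M[3]$ preserves a canonical (possibly empty) multicurve for which each $H_j$ is either cyclic or contains two independent pseudo-Anosov elements. Finite index subgroups of $H$ have the same canonical multicurve.
\item Two independent pseudo-Anosov elements have finite common centralizer. If a torsion free group of mapping classes contains such a pair, so does each of its nontrivial normal subgroups.
\item Solvable groups of mapping classes are finitely generated and virtually abelian. For $2g-2+n>0$, the maximal rank of an abelian subgroup of $\M(\Sigma_{g,n})$ is $3g-3+n$.
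\end{enumerate}
\end{prop}

\begin{thm}[Bell--Margalit~\cite{BeM}]\label{thm:BeM}
For $n\ge5$, every injective homomorphism from a finite index subgroup of $\M^*(\Sigma_{0,n})$ to $\M^*(\Sigma_{0,n})$ is the conjugation by a unique element. In particular, finite index subgroups have trivial centralizer.
\end{thm}

Let $\T$ be the Teichm\"uller space of $S$ and let $\ell_c$ be the hyperbolic length function of a curve $c$. Fix $\epsilon>0$ such that distinct simple closed geodesics of length less than $\epsilon$ are always disjoint. Let $\cJ\subset\M(S)$ be the conjugacy class of hyperelliptic involutions, that is, of involutions acting by $-1$ on $H_1(S)$. The fixed sets $H_\iota\subset\T$ of the elements $\iota\in\cJ$ form a locally finite family of disjoint complex hypersurfaces, each convex in the Weil--Petersson metric. Let $\cH$ be their union. The canonical embedding identifies the orbifolds $\cU/\PGL_3(\C)$ and $(\T\setminus\cH)/\M(S)$.

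Let $\cX$ be the universal cover of $\T\setminus\cH$. Then $\Pi$ and $\Pi^*$ are the groups of all lifts to $\cX$ of elements of $\M(S)$ and $\M^*(S)$, respectively, and we have an exact sequence
\[
1\longrightarrow K\longrightarrow\Pi^*\stackrel{\pi}{\longrightarrow}\M^*(S)\longrightarrow1,\qquad K=\pi_1(\T\setminus\cH).
\]
A \emph{meridian} is an element of $K$ freely homotopic to the positively oriented boundary of a small disk transverse to some $H_\iota$.

\begin{thm}[Harris~\cite{Ha}]\label{thm:free}
The group $K$ is free, with a basis consisting of one meridian around each $H_\iota$.
\end{thm}

This is the form in which the result is proved in~\cite[Section~3]{Ha}. A generic positive combination of the lengths of a filling system of curves is proper and strictly convex, so it has exactly one critical point on each $H_\iota$, a nondegenerate minimum. Passing such a point attaches a $1$-handle to the complement of $\cH$ in the sublevel set, and adds a meridian as a free generator.

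Choose an $\M^*(S)$-invariant system of disjoint tubular neighborhoods $N_\iota$ of the $H_\iota$, so thin that on each normal disk every length function varies by a factor less than $2$. Let $\cV$ be the set of components of the preimages in $\cX$ of the sets $N_\iota\setminus H_\iota$. The group $\Pi$ is transitive on $\cV$. Each $v\in\cV$ determines an involution $\iota_v$, and its stabilizer in $K$ is generated by a meridian $\mu_v$. All meridians arise in this way. By Theorem~\ref{thm:free}, nontrivial powers of $\mu_v$ and $\mu_w$ do not commute if $v\ne w$.

Let $C_v$ and $C_v^*$ be the stabilizers of $v$ in $\Pi$ and $\Pi^*$. The group $\pi(C_v^*)$ is the centralizer of $\iota_v$. Regarding $S/\iota_v$ as $\Sigma_{0,8}$, we get from the Birman--Hilden theorem an exact sequence
\begin{equation}\label{eq:Cv}
1\longrightarrow\langle r_v\rangle\longrightarrow C_v^*\longrightarrow\M^*(\Sigma_{0,8})\longrightarrow1.
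\end{equation}
Here $r_v$ is the lift of $\iota_v$ given by a positive half-turn of the normal disks. Thus $r_v^2=\mu_v$, the element $r_v$ is central in $C_v$, and a nontrivial power of $r_v$ fixes no element of $\cV$ other than $v$.

For $J\subseteq\cJ$, let $K_J=\pi_1(\T\setminus\bigcup_{\iota\in J}H_\iota)$. This is the quotient of $K$ by the meridians $\mu_v$ with $\iota_v\notin J$, so it is free on the basis elements indexed by $J$. The next lemma is our tool for controlling centralizers.

\begin{lem}\label{lem:supp}
Let $1\ne k\in K$ and let $Z$ be the centralizer of $k$ in $\Pi$.
\begin{enumerate}
\item If $k$ is not a power of a meridian, then a finite index subgroup of $\pi(Z)$ commutes with two distinct elements of $\cJ$.
\item If $k$ is trivial in $K_J$, then a finite index subgroup of $\pi(Z)$ commutes with an element of $\cJ\setminus J$.
\end{enumerate}
\end{lem}
\begin{proof}
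Write $k$ as a word in the basis elements indexed by a finite set $J_0$. For (1), consider the sets $I\subseteq\cJ$ such that the image of $k$ in $K_I$ is neither trivial nor conjugate to a power of a basis element. The set $J_0$ has this property, and $I$ has it if and only if $I\cap J_0$ does. So the minimal such sets lie in $J_0$. Each has at least two elements. Conjugation by $x\in\Pi$ induces an isomorphism $K_I\to K_{\pi(x)I}$ which respects meridians. Hence the union of the minimal sets is a finite $\pi(Z)$-invariant set, and (1) follows.

For (2), argue in the same way with the minimal sets $I$ such that $k$ is nontrivial in $K_I$. None of them is contained in $J$.
\end{proof}

\section{Separating curves and the sphere with seven punctures}\label{sec:3}
Let $d\subset S$ be a separating curve. It bounds a one-holed torus $S_d$. Collapsing $S_d$ to a marked point gives the surface $\Sigma_{2,1}$ and an exact sequence
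\[
1\longrightarrow\M(S_d)\longrightarrow\M^*(S)_d\longrightarrow\M^*(\Sigma_{2,1})\longrightarrow1,
\]
where $\M^*(S)_d$ is the stabilizer of $d$, and $\M(S_d)$ is the group of mapping classes supported in $S_d$. Put $U_d=\{\ell_d<\epsilon\}\subset\T$, and let $\cJ_d$ be the set of $\iota\in\cJ$ preserving $d$. If $H_\iota$ meets $U_d$, then $\iota\in\cJ_d$. Otherwise $d$ and $\iota(d)$ would bound disjoint one-holed tori with the same image in $H_1(S)$, which is impossible.

Let $W\subset\T(\Sigma_{2,1})$ be the locus where the marked point is a Weierstrass point. Fix a puncture $p$ of $\Sigma_{0,7}$, and let $\cG$ and $\cG^*$ be its stabilizers in $\M(\Sigma_{0,7})$ and $\M^*(\Sigma_{0,7})$. Passing to the double cover branched at the other six punctures, with one preimage of $p$ marked, gives a universal covering $\T(\Sigma_{0,7})\to\T(\Sigma_{2,1})\setminus W$. It is equivariant for an epimorphism
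\[
\lambda\colon\cG^*\longrightarrow\M^*(\Sigma_{2,1}),
\]
and its deck group is $\ker\lambda$. Indeed, both spaces fiber over $\T(\Sigma_{0,6})=\T(\Sigma_{2,0})$. The fiber of the first is the universal cover of the six-punctured sphere, and the fiber of the second is an intermediate cover.

A \emph{$p$-curve} is a curve in $\Sigma_{0,7}$ enclosing $p$ and exactly one other puncture. When the marked point goes once around a Weierstrass point, $p$ goes twice around a branch point. So the meridians around $W$ are, up to inversion, the elements $t_\alpha^2$ with $\alpha$ a $p$-curve. The group $\cG$ is transitive on $p$-curves, and $\cG^*$ acts on them faithfully. If $\cG^*_\alpha$ is the stabilizer of a $p$-curve $\alpha$, then $\cG^*_\alpha/\langle t_\alpha\rangle$ has finite index in $\M^*(\Sigma_{0,6})$. Theorem~\ref{thm:BeM} therefore gives:
\begin{equation}\label{eq:cent}
\text{\parbox{0.8\textwidth}{an element of $\cG^*_\alpha$ that commutes modulo $\langle t_\alpha\rangle$ with a finite index subgroup of $\cG^*_\alpha$ is a power of $t_\alpha$.}}
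\end{equation}

Let $\cE$ be the set of components of the preimages in $\cX$ of the sets $U_d\setminus\cH$, where $d$ runs over the separating curves. For $e\in\cE$ let $d(e)$ be the corresponding curve, and let $K_e$, $\Pi_e$, $\Pi_e^*$ be the stabilizers of $e$ in $K$, $\Pi$, $\Pi^*$. Put $R_d=\ker(K\to K_{\cJ_d})$.

\begin{prop}\label{prop:Pe}
Let $e\in\cE$ and $d=d(e)$. Then $\pi^{-1}(\M^*(S)_d)=R_d\rtimes\Pi_e^*$. There is an epimorphism $q_e\colon\Pi_e^*\to\cG^*$ such that $(\pi,q_e)$ is an isomorphism of\/ $\Pi_e^*$ onto the fiber product
\[
\M^*(S)_d\times_{\M^*(\Sigma_{2,1})}\cG^*.
\]
It sends each meridian lying in $K_e$ to $t_\alpha^{\pm2}$ for some $p$-curve $\alpha$.
\end{prop}
\begin{proof}
By a theorem of Mondello~\cite{Mo}, grafting a half-infinite cylinder and recording the boundary length is a homeomorphism from the Teichm\"uller space of hyperbolic genus two surfaces with one geodesic boundary component onto $\T(\Sigma_{2,1})\times\R_{>0}$. Apply this to the genus two side of $d$. We get an $\M^*(S)_d$-equivariant map $\Psi\colon\T\to\T(\Sigma_{2,1})$, and Fenchel--Nielsen coordinates show that $(\Psi,\ell_d)$ is a trivial bundle with fiber $\R^3$.

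We claim that $\Psi^{-1}(W)=\bigcup_{\iota\in\cJ_d}H_\iota$. The inclusion $\supseteq$ is clear. If $\Psi(X)\in W$, then by equivariance the genus two side of $X$ has an isometric hyperelliptic involution, which turns the boundary through half its length. The elliptic involution of the one-holed torus does the same. So the two glue to a hyperelliptic involution of $X$ preserving $d$.

It follows that both maps
\[
U_d\setminus\cH\longrightarrow\T\setminus\bigcup_{\iota\in\cJ_d}H_\iota\stackrel{\Psi}{\longrightarrow}\T(\Sigma_{2,1})\setminus W
\]
are homotopy equivalences respecting meridians up to orientation. Thus $K_e\to K_{\cJ_d}\to\ker\lambda$ are isomorphisms. Since $\Pi_e^*$ maps onto $\M^*(S)_d$, we obtain the semidirect product. A lift $\cX\to\T(\Sigma_{0,7})$ of $\Psi$ is equivariant for a homomorphism $q_e\colon\Pi_e^*\to\cG^*$. The map $(\pi,q_e)$ is a morphism of extensions of $\M^*(S)_d$ which is bijective on the kernels, so it is an isomorphism.
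\end{proof}

Put $B_e=\ker q_e$. Then $\pi$ maps $B_e$ isomorphically onto $\M(S_d)$, and $B_{xe}=xB_ex^{-1}$ for $x\in\Pi^*$, by naturality. Call $b\in B_e$ \emph{hyperbolic} if $\pi(b)$ is pseudo-Anosov on $S_d$. Since $\M(S_d)$ maps onto $\SL_2(\Z)$, the commutator subgroup of any finite index subgroup of $B_e$ contains hyperbolic elements.

We say that $v\in\cV$ and $e\in\cE$ are \emph{incident} if $\mu_v\in K_e$, and we let $\cV_e$ be the set of all $v$ incident to $e$.

\begin{lem}\label{lem:inc}\
\begin{enumerate}
\item For $v\in\cV$, the map $e\mapsto d(e)$ is a bijection from the elements of $\cE$ incident to $v$ to the separating curves preserved by $\iota_v$.
\item For $e\in\cE$, there is a $q_e$-equivariant bijection $\alpha_e$ from $\cV_e$ to the set of $p$-curves. If $v\in\cV_e$, then $B_e\le C_v$, $r_v\in\Pi_e$ and $q_e(r_v)=t_{\alpha_e(v)}^{\pm1}$.
\item If a hyperbolic element of $B_e$ lies in $B_{e'}$, then $e=e'$.
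\end{enumerate}
\end{lem}
\begin{proof}
By Proposition~\ref{prop:Pe}, the group $R_d$ acts simply transitively on the elements of $\cE$ over $d$.

(1) If $\iota_v\notin\cJ_d$, then $\mu_v\in R_d$, so $v$ is incident to no $e$ over $d$. If $\iota_v\in\cJ_d$, then $H_{\iota_v}$ meets $U_d$, so $\mu_v\in K_e$ for some $e$ over $d$. Suppose that also $\mu_v\in K_{ke}$ with $k\in R_d$, say $\mu_v=kyk^{-1}$ with $y\in K_e$. Projecting to $\Pi_e^*$ gives $y=\mu_v$. Hence $k\in\langle\mu_v\rangle\cap R_d=1$.

(2) Define $\alpha=\alpha_e(v)$ by $q_e(\mu_v)=t_\alpha^{\pm2}$. This map is equivariant, hence surjective, and it is injective because $q_e$ is injective on $K_e$. In particular $B_e$ fixes $v$. The element $r_v$ fixes $v$ and $d(e)$, so it fixes $e$ by (1). It is central in $C_v\cap\Pi_e$, whose image under $q_e$ is $\cG\cap\cG^*_\alpha$. By~\eqref{eq:cent}, $q_e(r_v)$ is a power of $t_\alpha$, and its square is $t_\alpha^{\pm2}$.

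(3) Let $b$ be the element in question and $d=d(e)$. The torus $S_d$ is the unique pseudo-Anosov component of every nontrivial power of $\pi(b)$. So $d(e')=d$, and $e'=ke$ with $k\in R_d$. Projecting to $\Pi_e^*$ as in (1), we see that $k$ commutes with $b$. If $k\ne1$, then by Lemma~\ref{lem:supp}(2) a nontrivial power of $\pi(b)$ commutes with some $\iota\notin\cJ_d$. But such an $\iota$ must preserve $S_d$, a contradiction.
\end{proof}

\section{Connectivity}\label{sec:4}
Consider the bipartite graph on $\cV\sqcup\cE$ whose edges are the incident pairs.

\begin{prop}\label{prop:conn}
The incidence graph is connected.
\end{prop}
\begin{proof}
Let $\cA$ be the coarse moduli space of principally polarized abelian threefolds and $\overline\cA$ its Satake compactification. The space $\cA$ has dimension $6$, and the boundary $\partial\overline\cA$ has dimension $3$. The product $\chi_{18}$ of the even theta constants is a modular form whose zero set in $\cA$ consists of the hyperelliptic Jacobians and the decomposable abelian varieties~\cite{Ig}. Embed $\overline\cA$ in a projective space by modular forms of a suitable weight. Then a power of $\chi_{18}$ defines a hyperplane. Choose inside this hyperplane a linear subspace $L$ of codimension $4$ that misses $\partial\overline\cA$.

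Let $O\subset\T$ be the union of all $N_\iota$ and all sets $\{\ell_d<\epsilon/2\}$ with $d$ separating. Let $Y_0\subset\cA$ be the set of Jacobians of points of $\T\setminus O$. We claim that $Y_0$ is closed in $\cA$. The Torelli map extends continuously to the Deligne--Mumford compactification, and the preimage of $\cA$ consists of the stable curves all of whose nodes are separating~\cite{Na}. A limit of curves from $\T\setminus O$ has no separating node. So if it maps to $\cA$, it is smooth, and it again comes from the closed invariant set $\T\setminus O$. This proves the claim. Consequently $Y_0\cup\partial\overline\cA$ is compact. It misses $L$, and so it misses every linear subspace $L'$ of codimension $5$ in the projective space that is close enough to $L$.

Let $Y\subset\cA$ be the smooth Zariski open set of Jacobians of quartics without nontrivial automorphisms. Its preimage in $\cX$ is the complement of a proper analytic subset, and is therefore a connected covering space of $Y$. For Zariski generic $L'$, the curve $Y\cap L'$ is connected and $\pi_1(Y\cap L')\to\pi_1(Y)$ is onto~\cite[Theorem~1.1]{FL}. Choose such an $L'$ close to $L$. The preimage $Y'\subset\cX$ of $Y\cap L'$ is then connected and $\Pi$-invariant. It is covered by the open sets $v\in\cV$ and $e^-=e\cap\{\ell_{d(e)}<\epsilon/2\}$ for $e\in\cE$.

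Distinct elements of $\cV$ are disjoint. If $v$ meets $e^-$, then the normal disk through the image of a common point lies in $U_{d(e)}$, so $v$ and $e$ are incident. Suppose that distinct $e,e'\in\cE$ meet. Then $d=d(e)$ and $d'=d(e')$ are disjoint, so $U_d\cap U_{d'}$ is connected and meets $\cH$. A component of $e\cap e'$ covers $(U_d\cap U_{d'})\setminus\cH$, and is therefore stabilized by a meridian. Thus $e$ and $e'$ have a common neighbor.

It follows that the sets of our cover that meet $Y'$ all belong to one component of the graph. This component is $\Pi$-invariant. Since $\Pi$ is transitive on $\cV$ and every $e$ has a neighbor, it is the whole graph.
\end{proof}

A \emph{square} $(v,w;e,e')$ consists of distinct $v,w\in\cV$, both incident to both of $e,e'\in\cE$, where $d(e)$ and $d(e')$ are distinct and disjoint. Recall that the separating curves preserved by $\iota_v$ correspond to the curves in $S/\iota_v=\Sigma_{0,8}$ enclosing three punctures.

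\begin{prop}\label{prop:sq}\
\begin{enumerate}
\item Any two elements of $\cE$ incident to $v$ are joined by a sequence in which consecutive terms $e,e'$ belong to a square $(v,w;e,e')$.
\item Any two elements of $\cV$ are joined by a sequence in which consecutive terms belong to a square.
\end{enumerate}
\end{prop}
\begin{proof}
We first construct a square. Let $v$ and $e$ be incident, $d=d(e)$ and $\alpha=\alpha_e(v)$. The group $\cG$ is generated by the half-twists $\sigma_1,\dots,\sigma_5$ along a chain of arcs joining the six punctures other than $p$. Choose the chain so that the first arc crosses $\alpha$ once and the others miss $\alpha$. The elements $\lambda(\sigma_i)$ are the Dehn twists about a chain of curves $c_1,\dots,c_5$, which we view in $S\setminus S_d$. Let $d'$ be the boundary of a neighborhood of $c_4\cup c_5$.

The image $\lambda(t_\alpha^{\pm1})$ of $\iota_v$ commutes with $\lambda(\sigma_4)$ and $\lambda(\sigma_5)$, so $\iota_v$ preserves $d'$. Let $e'$ be the element over $d'$ incident to $v$. The group $B_{e'}$ fixes $v$ and $d$, so it fixes $e$. The subgroups $q_e(B_{e'})$ and $\langle\sigma_4,\sigma_5\rangle$ of $\cG\cap\cG^*_\alpha$ have the same image under $\lambda$. The kernel of $\lambda$ on $\cG\cap\cG^*_\alpha$ is $q_e(K_e\cap C_v)=\langle t_\alpha^2\rangle$, which is central there. Hence these two subgroups have the same commutator subgroup.

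Let $x\in\Pi_e$ be the element with $(\pi,q_e)(x)=(t_{c_1},\sigma_1)$. It commutes with $[B_{e'},B_{e'}]$, since this holds after applying the injective map $(\pi,q_e)$. By Lemma~\ref{lem:inc}(3), $xe'=e'$. As $\sigma_1(\alpha)\ne\alpha$, we obtain a square $(v,xv;e,e')$.

Both statements are now checked on generators, in the manner of Putman~\cite{Pu}.

(1) The group $C_v$ is transitive on ordered pairs of distinct disjoint curves in $\Sigma_{0,8}$ enclosing three punctures each. So every such pair comes from a square containing $v$. It remains to see that the disjointness graph of these curves is connected. Only the third of the seven standard half-twists generating $\M(\Sigma_{0,8})$ moves the curve around the punctures $1,2,3$. Both this curve and its image miss the curve around $6,7,8$. So the component of the first curve is invariant, and it is the whole graph by transitivity.

(2) Consider the class of $v$ under the equivalence relation on $\cV$ generated by squares. Its stabilizer contains $C_v$ and $x$. It therefore contains $B_e$ and lifts of all the $\sigma_i$, and hence all of $\Pi_e$. Thus each set $\cV_e$ lies in a single class. Now apply Proposition~\ref{prop:conn}.
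\end{proof}

\section{Recognition of meridians}\label{sec:5}
Fix $v\in\cV$ and put $\iota=\iota_v$. Let $\gamma$ be a curve in $S/\iota=\Sigma_{0,8}$ with four punctures on each side. Its preimage is a bounding pair $\{a,b\}$. The involution $\iota$ exchanges $a$ and $b$ and preserves each side. Let $Z_\gamma\le\M(S)$ be the group of elements commuting with $\iota$ and preserving $a$.

\begin{lem}\label{lem:prod}
There are $w\in\cV\setminus\{v\}$ and a homomorphism $s\colon Z_\gamma\to C_v\cap C_w$ with $\pi\circ s=\mathrm{id}$.
\end{lem}
\begin{proof}
The set $D=\{X\in H_\iota:\ell_a(X)<\epsilon\}$ is nonempty, convex and $Z_\gamma$-invariant. For $X\in D$ and $0\le\theta\le1$, let $X_\theta$ be obtained from $X$ by twisting along $a$ through the distance $\theta\ell_a(X)$. With the appropriate direction of twisting, $X_1$ lies in $H_{\iota'}$, where $\iota'=t_a\iota t_a^{-1}\ne\iota$.

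Suppose that $0<\theta<1$ and that $X_\theta$ has a hyperelliptic involution $\kappa$. The geodesic $\kappa(a)$ is shorter than $\epsilon$, so it crosses neither $a$ nor $b$. It is homologous to $\pm a$. Since both sides have genus one, it equals $a$ or $b$, and the same holds for $\kappa(b)$. The homology groups of the two sides embed in $H_1(S)$ with different images. So $\kappa$ preserves each side and acts on its homology by $-1$. An orientation-preserving isometry of a side is determined by its action on homology, so $\kappa$ agrees with $\iota$ on each side. But the two restrictions of $\iota$ are not compatible with the gluing of $X_\theta$, which was changed along $a$ and not along $b$. This contradiction shows that $X_\theta\notin\cH$.

Lift the map $(X,\theta)\mapsto X_\theta$ to a map $h\colon D\times(0,1)\to\cX$. Since $D$ is connected, the paths $\theta\mapsto h(X,\theta)$ all start in one element of $\cV$, which we may take to be $v$, and all end in one element $w$, with $\iota_w=\iota'$. Each $z\in Z_\gamma$ has a unique lift $s(z)$ satisfying $s(z)h(X,\theta)=h(zX,\theta)$. The map $s$ is a homomorphism, and its image fixes $v$ and $w$.
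\end{proof}

The braid groups of the two disks bounded by $\gamma$ lift to commuting subgroups of $Z_\gamma$, supported on the two sides of $\{a,b\}$. The pure braid group on four strands is the direct product of its center and $\PM(\Sigma_{0,5})$. Applying $s$ to the latter factors, we obtain a subgroup
\begin{equation}\label{eq:prod}
A_0\times A_1\times A_2\le\Pi,\qquad A_0=\langle\mu_v,\mu_w\rangle,\quad A_1\cong A_2\cong\PM(\Sigma_{0,5}),
\end{equation}
where $A_0$ is free of rank two and $A_1\times A_2\le C_v$.

For the rest of this section, $\Gamma\le\Pi$ has finite index, $f\colon\Gamma\to\Pi$ is injective, and $\varphi=\pi\circ f$ takes values in $\M[3]$. Note that $\ker\varphi$ is free, since it embeds in $K$. We replace each $A_i$ by $A_i\cap\Gamma$.

\begin{lem}\label{lem:bp}
There is a bounding pair $\beta(\gamma)$ with sides $S_1,S_2$, preserved by $\varphi(A_1\times A_2)$, such that for $i=1,2$ the group $A_i$ embeds with finite index in $\PM(S_i)$ and acts trivially on the other side. Any element of $\M[3]$ commuting with a finite index subgroup of $\varphi(A_1\times A_2)$ is a multitwist about $\beta(\gamma)$.
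\end{lem}
\begin{proof}
Cut $S$ along the canonical multicurve of $H=\varphi(A_0\times A_1\times A_2)$. On a component where the image of $H$ is not cyclic, exactly one $A_i$ acts nontrivially, by Proposition~\ref{prop:NT}(3). We say that $A_i$ \emph{owns} this component.

In each $A_i$, any two nontrivial normal subgroups meet nontrivially, and no nontrivial normal subgroup is solvable. Suppose that $\varphi$ is injective on $A_i$. The kernel of the action of $A_i$ on the union of the components it owns is solvable, hence trivial. So $A_i$ acts faithfully on one of them, which we call $S_i$. If $i\ne0$, then $A_i$ contains $\Z^2$. In that case $\chi(S_i)\le-2$, with equality only for a two-holed torus.

Since $\ker\varphi$ contains no $\Z^2$, the map $\varphi$ is injective on at least two of the factors. We claim that it is injective on $A_1$ and $A_2$. Suppose, say, that $N=A_1\cap\ker\varphi$ is nontrivial, so that $S_0$ and $S_2$ are defined.

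Assume first that $A_1$ owns no component. Then $\varphi(A_1)$ is torsion free, nilpotent and virtually abelian, so it is free abelian. The group $A_1$ is the fundamental group of a finite aspherical $2$-complex of Euler characteristic at least $\chi(\PM(\Sigma_{0,5}))=2$. This Euler characteristic is the alternating sum of the ranks of $H_0(N)$, $H_1(N)$ and $H_2(N)$ over the domain $\Z[\varphi(A_1)]$. Hence $H_2(N)\ne0$, which is impossible because $N$ is free.

Assume next that $A_1$ owns a component $S_1$. As $\chi(S)=-4$, the components $S_0$ and $S_1$ are one-holed tori, $S_2$ is a two-holed torus, and there are no others. A nontrivial element of $f([N,N])\le[K,K]$ is not a power of a meridian. By Lemma~\ref{lem:supp}(1), a finite index subgroup of $\varphi(A_0\times A_2)$ commutes with distinct $\kappa,\kappa'\in\cJ$. This subgroup contains elements whose only pseudo-Anosov component is $S_0$, and likewise for $S_2$. So $\kappa$ and $\kappa'$ preserve $S_0$, $S_2$, and therefore $S_1$. The element $\tau=\kappa\kappa'\ne1$ acts trivially on $H_1(S)$, and hence trivially on $S_0$ and $S_1$. It also acts trivially on $S_2$, where it commutes with independent pseudo-Anosov elements. Thus $\tau$ is a multitwist about $\partial S_0\cup\partial S_1$, and it commutes with $\kappa$. This contradicts $\kappa\tau\kappa=\tau^{-1}$, and the claim is proved.

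Now $S_1$ and $S_2$ are two-holed tori and exhaust the Euler characteristic, so they are the sides of a bounding pair. The group $\PM(\Sigma_{1,2})$ is isomorphic to the stabilizer of a puncture in $\M(\Sigma_{0,5})$, by passing to the quotient by the involution that exchanges the two punctures. So Theorem~\ref{thm:BeM} shows that the image of $A_i$ in $\PM(S_i)$ has finite index. The last assertion follows from Proposition~\ref{prop:NT}(1)--(3).
\end{proof}

We now let $\gamma$ vary.

\begin{lem}\label{lem:irr}
No nontrivial element of $\M[3]$ commutes with a finite index subgroup of $\varphi(C_v\cap\Gamma)$.
\end{lem}
\begin{proof}
Suppose that $1\ne\tau\in\M[3]$ commutes with $\varphi(C)$, where $C$ has finite index in $C_v\cap\Gamma$. By Lemma~\ref{lem:bp}, $\tau$ is a multitwist about $\beta(\gamma)$ for every $\gamma$. Choose a curve $c$ in its support. Then $c$ belongs to every $\beta(\gamma)$ and is preserved by $\varphi(C)$. Let $\rho$ be the resulting representation of $C$ on the four-dimensional symplectic space $V=[c]^\perp/\R[c]$, where $[c]\in H_1(S;\R)$. Multitwists about any $\beta(\gamma)$ act trivially on $V$. In particular $\rho$ is trivial on $C\cap\langle r_v\rangle$, by Lemma~\ref{lem:bp}.

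Place the eight punctures of $S/\iota$ on a circle in the plane. For a set $I$ of three or four punctures, let $D_I$ be a thin neighborhood of its convex hull. Consider the elements of $C$ whose images under~\eqref{eq:Cv} are supported in $D_I$. Let $G_I$ be the identity component of the Zariski closure of their image under $\rho$.

Let $|I|=4$. Apply Lemma~\ref{lem:bp} to $\gamma=\partial D_I$, with $A_1$ coming from $D_I$. The subgroup of $C$ defining $G_I$ is commensurable with the group generated by $A_1$, $r_v$ and the lift $s(t_at_b)$ of the full twist. The last two elements commute with $A_1\times A_2$, so $\rho$ kills their powers in $C$. Hence $G_I=\SL(V_I)$, where $V_I\subset V$ is the image of $H_1(S_1;\R)$ and the action on $V_I^\perp$ is trivial.

View $A_1$ as a group of mapping classes of the five-punctured sphere $D_I/\partial D_I$. By Theorem~\ref{thm:BeM}, the embedding $A_1\to\PM(S_1)\le\M(\Sigma_{0,5})$ is induced by a homeomorphism. Up to sign, the action of $\PM(S_1)$ on $V_I$ is given by forgetting the distinguished puncture of $\Sigma_{0,5}$ and applying the homomorphism $\M(\Sigma_{0,4})\to\PSL_2(\Z)$, which has finite kernel. So the action of $A_1$ on $V_I$ is given by forgetting one puncture $y$ of $D_I/\partial D_I$. For a triple $I'\subset I$, it follows that $G_{I'}$ is abelian if $y\in I'$, and that $G_{I'}=G_I$ otherwise.

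Call a triple $I'$ \emph{small} if $G_{I'}$ is abelian. We have shown that each set of four punctures contains either no small triple or exactly three. We claim that some puncture lies in all small triples.

On a set of five punctures, join two by an edge if the complementary triple is small. Each vertex has degree $0$ or $3$. So the graph is either edgeless, or complete on four vertices with one isolated vertex. In the second case the small triples are exactly those containing the isolated vertex, which we call the center of the set.

Suppose that $I_0$ is a small triple. For $u\notin I_0$, the three small triples in $I_0\cup\{u\}$ have a unique common point. For any further puncture $u'$, this point is the center of $I_0\cup\{u,u'\}$. So it is a point $y_0\in I_0$ independent of $u$. Every triple containing $y_0$ lies in some $I_0\cup\{u,u'\}$, and is therefore small. If a triple $I'$ omits $y_0$, then the other three triples in $I'\cup\{y_0\}$ are small, so $I'$ is not. This proves the claim.

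We can thus choose six punctures, numbered $1,\dots,6$ in cyclic order, that contain no small triple. Then
\[
G_{123}=G_{1234}=G_{234}=G_{2345}=G_{345}=G_{3456}=G_{456}\cong\SL_2(\R).
\]
But $D_{123}$ and $D_{456}$ are disjoint and $\rho$ kills $C\cap\langle r_v\rangle$. So $G_{123}$ commutes with $G_{456}$, a contradiction.
\end{proof}

\begin{prop}\label{prop:mer}
If $m\ne0$ and $\mu_v^m\in\Gamma$, then $f(\mu_v^m)$ is a nontrivial power of a meridian.
\end{prop}
\begin{proof}
The element $\mu_v^m$ is central in $C_v\cap\Gamma$, so $f(\mu_v^m)\in K$ by Lemma~\ref{lem:irr}. Suppose that it is not a power of a meridian. By Lemma~\ref{lem:supp}(1), a finite index subgroup of $\varphi(C_v\cap\Gamma)$ commutes with distinct $\kappa,\kappa'\in\cJ$. Since $1\ne\kappa\kappa'\in\M[3]$, this contradicts Lemma~\ref{lem:irr}.
\end{proof}

\section{Automorphisms and the abstract commensurator}\label{sec:6}
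\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a finite index subgroup $\Gamma_0\le\Gamma\cap\Pi$ with $\pi f(\Gamma_0)\le\M[3]$. By Proposition~\ref{prop:mer}, for each $v\in\cV$ there is a unique $\Phi(v)\in\cV$ such that $f$ sends a nontrivial power of $\mu_v$ to a power of $\mu_{\Phi(v)}$. The map $\Phi$ is injective, since powers of distinct meridians do not commute, and
\begin{equation}\label{eq:equiv}
\Phi(xv)=f(x)\Phi(v)\qquad\text{for all }x\in\Gamma,\ v\in\cV.
\end{equation}
We show in four steps that $\Phi$ is induced by an element of $\Pi^*$.

\textit{Step 1. For each $v\in\cV$ there is a coset $\Omega_v=g_v\langle r_v\rangle\subset\Pi^*$ whose elements $g$ satisfy $gv=\Phi(v)$ and $f(x)\in gxg^{-1}\langle r_{\Phi(v)}\rangle$ for all $x\in C_v\cap\Gamma_0$.}

By~\eqref{eq:equiv}, $f$ maps $C_v\cap\Gamma_0$ into $C_{\Phi(v)}$. Let $x\in C_v\cap\Gamma_0$. If $f(x)\in\langle r_{\Phi(v)}\rangle$, then $x$ is central in $C_v\cap\Gamma_0$, so $x\in\langle r_v\rangle$. Conversely, if $x\in\langle r_v\rangle$, then $\pi f(x)$ has finite order and is therefore trivial. So $f(x)\in K\cap C_{\Phi(v)}\le\langle r_{\Phi(v)}\rangle$. Thus, after moving $\Phi(v)$ to $v$ by an element of $\Pi$, the map $f$ induces an injection of a finite index subgroup of $\M^*(\Sigma_{0,8})$ into $\M^*(\Sigma_{0,8})$. Theorem~\ref{thm:BeM} and~\eqref{eq:Cv} provide $g_v$.

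\textit{Step 2. The map $\Phi$ extends to $\cE$, with $\Phi(e)=ge$ whenever $v\in\cV_e$ and $g\in\Omega_v$. For each $e\in\cE$ there is a coset $\Omega_e=g_eB_e$ whose elements $g$ agree with $\Phi$ on $\{e\}\cup\cV_e$ and satisfy $f(x)\in gxg^{-1}B_{\Phi(e)}$ for all $x\in\Pi_e\cap\Gamma_0$.}

Let $B$ be the commutator subgroup of $B_e\cap\Gamma_0$. Let $v\in\cV_e$ and $g\in\Omega_v$. Since $B_e\le C_v$ and $r_{\Phi(v)}$ is central in $C_{\Phi(v)}$, the map $f$ agrees on $B$ with the conjugation by $g$. So $f(B)$ lies in $B_{ge}$ and contains hyperbolic elements. By Lemma~\ref{lem:inc}(3), the element $\Phi(e)=ge$ does not depend on $v$ or $g$, and it is fixed by the normalizer of $f(B)$. Hence $\Phi$ preserves incidence and $f(\Pi_e\cap\Gamma_0)\le\Pi_{\Phi(e)}$. After composing $f$ with a conjugation, we may assume for the rest of this step that $\Phi(e)=e$.

Let $x\in B_e\cap\Gamma_0$. By Step~1 and Lemma~\ref{lem:inc}(2), $q_ef(x)$ is a power of the twist about $\alpha_e(\Phi(v))$ for every $v\in\cV_e$. These curves are distinct, so $f(x)\in B_e$. Conversely, let $x\in\Pi_e\cap\Gamma_0$ with $f(x)\in B_e$. By~\eqref{eq:equiv}, $x$ fixes $\cV_e$ pointwise. So $q_e(x)$ fixes all $p$-curves, and $x\in B_e$.

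Thus $f$ induces an injection of the finite index subgroup $q_e(\Pi_e\cap\Gamma_0)$ of $\M^*(\Sigma_{0,7})$ into $\cG$. By Theorem~\ref{thm:BeM}, it is the conjugation by some $h\in\M^*(\Sigma_{0,7})$. Evaluating it on powers of meridians gives $h(\alpha_e(v))=\alpha_e(\Phi(v))$ for all $v\in\cV_e$. So $h$ takes $p$-curves to $p$-curves, which forces $h(p)=p$. Take $\Omega_e=q_e^{-1}(h)$.

\textit{Step 3. If $v$ and $e$ are incident, then $\Omega_v\cap\Omega_e$ consists of a single element $g(v,e)$.}

The element $u=g_v^{-1}g_e$ fixes $v$ and $e$. Put $\alpha=\alpha_e(v)$. For $x\in C_v\cap\Pi_e\cap\Gamma_0$ we have
\[
g_v^{-1}f(x)g_v\in x\langle r_v\rangle\cap uxu^{-1}B_e.
\]
So $q_e(u)\in\cG^*_\alpha$ commutes modulo $\langle t_\alpha\rangle$ with a finite index subgroup of $\cG^*_\alpha$. By~\eqref{eq:cent} and Lemma~\ref{lem:inc}(2), $u\in\langle r_v\rangle B_e$, and the two cosets meet. They meet only once, because $\langle r_v\rangle\cap B_e=1$.

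\textit{Step 4. The element $g(v,e)$ is independent of $v$ and $e$.}

Let $(v,w;e,e')$ be a square. Both $g(v,e)$ and $g(v,e')$ send $w$ to $\Phi(w)$. So $g(v,e)^{-1}g(v,e')$ is a power of $r_v$ fixing $w$, and it is trivial. By Proposition~\ref{prop:sq}(1), $g(v,e)=g(v)$ depends only on $v$. For the same square, $g(v)^{-1}g(w)$ lies in $B_e\cap B_{e'}$. This group is trivial, because $\pi$ embeds it in $\M(S_{d(e)})\cap\M(S_{d(e')})=1$. By Proposition~\ref{prop:sq}(2), $g(v)=g$ is constant.

We now have $\Phi(v)=gv$ for all $v$. By~\eqref{eq:equiv}, the elements $f(x)$ and $gxg^{-1}$ act in the same way on $\cV$, for every $x\in\Gamma$. It remains to observe that $\Pi^*$ acts faithfully on $\cV$. The image under $\pi$ of the kernel of this action is a normal subgroup centralizing the infinite normal subgroup generated by $\cJ$. It is therefore finite, and hence trivial, since $\M^*(S)$ has no nontrivial finite normal subgroup. Moreover, no nontrivial element of $K$ fixes two elements of $\cV$. Thus $f(x)=gxg^{-1}$. Any element with this property induces $\Phi$, so $g$ is unique.
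\end{proof}

\begin{cor}\label{cor:aut}\
\begin{enumerate}
\item $\Com(\Pi)\cong\Aut(\Pi)\cong\Pi\rtimes\Z_2$.
\item $\Out(\Pi)\cong\Z_2$, generated by complex conjugation. In particular, $K$ is characteristic in $\Pi$.
\item Every finite index subgroup of\/ $\Pi^*$ is co-Hopfian and has finite outer automorphism group.
\end{enumerate}
\end{cor}
\begin{proof}
By Theorem~\ref{thm:main}, conjugation gives isomorphisms of $\Pi^*$ onto $\Aut(\Pi)$ and onto $\Com(\Pi)$. This proves (1) and (2). An injective endomorphism of a finite index subgroup $\Gamma$ is a conjugation in $\Pi^*$, so it preserves the index and is onto. Also $\Out(\Gamma)\cong N_{\Pi^*}(\Gamma)/\Gamma$, which is finite.
\end{proof}

The discriminant complement itself has a few more automorphisms.

\begin{cor}\label{cor:disc}
The group $\Out(\pi_1(\cU))$ is cyclic of order $6$, and it acts faithfully on $H_1(\cU)\cong\Z_{27}$.
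\end{cor}
\begin{proof}
The discriminant is irreducible of degree $27$. So its winding number, along the lift of a loop to the space of quartic forms, gives an isomorphism $H_1(\cU)\cong\Z_{27}$. The kernel of $\pi_1(\cU)\to\Pi$ is central, and it is the image of $\pi_1(\PGL_3(\C))\cong\Z_3$. The generating loop $\operatorname{diag}(e^{i\theta},1,1)$ multiplies the discriminant by $e^{36i\theta}$. Hence the kernel has order $3$ and maps onto $9\Z_{27}$. It is the whole center, since $\Pi$ has trivial center by Theorem~\ref{thm:main}.

By Corollary~\ref{cor:aut}, up to inner automorphisms and complex conjugation, every automorphism of $\pi_1(\cU)$ induces the identity on $\Pi$. It then has the form $x\mapsto x\zeta(x)$, where $\zeta$ is one of the three homomorphisms from $\pi_1(\cU)$ to its center. Each $\zeta$ vanishes on the center, so all three maps are automorphisms. They act on $\Z_{27}$ by multiplication by $1$, $10$ and $19$, while complex conjugation acts by $-1$. These units generate a cyclic group of order $6$.
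\end{proof}

Once a commensurator is known, its finite subgroups can be used to separate commensurability classes. We take this idea from Soroko~\cite{So}, who applied it to Artin groups, building on work of Cumplido and Paris~\cite{CP}.

\begin{cor}\label{cor:mcg}
The group $\Pi$ is not commensurable with $\M(\Sigma_{g,n})$ for any $g$ and $n$.
\end{cor}
\begin{proof}
The group $C_v$ contains $\Z^6$. An abelian subgroup of $\Pi$ either embeds in $\M(S)$, or meets $K$ in an infinite cyclic group. In the second case its image virtually centralizes a hyperelliptic involution, by Lemma~\ref{lem:supp}(2) with $J=\varnothing$, and so has rank at most $5$. Thus the maximal rank of an abelian subgroup of $\Pi$ is $6$.

Suppose that $\Pi$ is commensurable with $\M(\Sigma_{g,n})$. Then $(g,n)$ is one of $(0,9)$, $(1,6)$, $(2,3)$, $(3,0)$. In these cases $\Com(\M(\Sigma_{g,n}))\cong\M^*(\Sigma_{g,n})$ by~\cite{Iv2,Kor}, so $\Pi^*\cong\M^*(\Sigma_{g,n})$. The group $\Pi$ contains the automorphism group $\PSL_2(\mathbb F_7)$ of the Klein quartic, which acts faithfully on no surface of genus less than three. By Nielsen realization, $(g,n)=(3,0)$. The only subgroup of index two in $\M^*(S)$ is the perfect group $\M(S)$. But $\Pi$ has abelianization $\Z_9$, by the proof of Corollary~\ref{cor:disc}. This is a contradiction.
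\end{proof}

Our argument depends on the freeness of $K$. This in turn reflects the fact that the locus of plane quartics is the complement of a totally geodesic divisor in the moduli space of curves. No such description is available in higher degree, and the following problem remains.

\begin{que}
Does Theorem~\ref{thm:main} hold for the moduli space of smooth plane curves of degree $d\ge5$?
\end{que}

\end{document}
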